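\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\vac}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title[Associated varieties of reductive orbifolds]{The associated variety of an orbifold vertex algebra for a reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

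\begin{abstract}
We describe the associated variety of the fixed point algebra $V^G$, where $V$ is a simple, strongly finitely generated vertex operator algebra of CFT type and $G$ is any reductive group of automorphisms. In general it is larger than $X_V\git G$. We deform $X_V$ to a family $\cX$ over $\g=\Lie G$ and prove that $\cX\git G\to X_{V^G}$ is finite and surjective. If $V$ is freely generated, or if the action is inner, then $\cX=\g\times X_V$ and the map is birational. This proves the equidimensionality conjecture of Arakawa and Moreau for all reductive orbifolds of simple freely generated algebras and of admissible affine vertex algebras.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The associated variety $X_V$ of a vertex algebra $V$ is the maximal spectrum of $R_V=V/C_2(V)$ (cf.\ \cite{Ar1}). It has been studied mostly for affine vertex algebras and $\mathcal W$--algebras (cf.\ \cite{Ar2}, \cite{AM2}, \cite{SYZ}). T.~Arakawa and A.~Moreau conjectured in \cite[Conjecture 1]{AM1} that $X_V$ is equidimensional for every simple, strongly finitely generated vertex operator algebra of CFT type.

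Many such algebras are orbifolds $V^G$. For finite $G$, M.~Miyamoto proved that cyclic orbifolds preserve $C_2$--cofiniteness \cite{Mi}, and associated varieties are the subject of the recent preprint \cite{R} by A.~Riesen. For reductive $G$, A.~Linshaw proved strong finite generation for orbifolds of free field algebras and of affine vertex algebras of generic level (cf.\ \cite{Lin1}--\cite{Lin3}). These orbifolds have many generators and complicated relations, so their varieties are hard to compute from a presentation. Moreover, the natural guess $X_{V^G}=X_V\git G$ fails. The variety of $L_1(\mathfrak{sl}_2)$ is a point, while its $PSL_2$--orbifold is the Virasoro algebra of central charge $1$, whose variety is a line.

In this paper we describe $X_{V^G}$ for an arbitrary reductive group.

\subsection*{Twisted products}
Let $V=\bigoplus_{\Delta\in\frac12\Z_{\ge0}}V_\Delta$ be a simple, strongly finitely generated, purely even vertex operator algebra with $V_0=\C\vac$. Let $G$ be a reductive group, possibly disconnected, acting rationally and faithfully on $V$ and fixing the conformal vector. For each $\xi\in\g=\Lie G$, the formula
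\[
Y^\xi(a,z)=Y(e^{z\xi}a,z)
\]
defines a new vertex algebra $V^\xi$ on the space $V$. We put
\[
\cX=\{(\xi,x)\mid \xi\in\g,\ x\in X_{V^\xi}\}.
\]
This is an affine $G$--variety whose fibre over $0\in\g$ is $X_V$. Every $V^\xi$ contains $V^G$ as a vertex subalgebra, so restriction gives a morphism
\[
\Phi:\cX\git G\longrightarrow X_{V^G}.
\]

\subsection*{The variety $X_{V^G}$}

\begin{theorem}\label{main}
The morphism $\Phi$ is finite and surjective. If $\xi$ is regular semisimple, then the fibre of $\Phi$ through the class of $(\xi,x)$ is a single point.
\end{theorem}

For finite $G$ this gives a bijection $X_V/G\to X_{V^G}$, and we claim no novelty in that case. The main part of the theorem is surjectivity. Given $\varphi\in X_{V^G}$, we construct $(\xi,x)$ in three stages.
\begin{itemize}
\item Cramer's rule shows that the correlation functions of $V$ defined by $\varphi$ are exponential polynomials, up to poles on the diagonals (Section \ref{sec-ode}). It also shows that $V^G$ is strongly finitely generated.
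\item The exponents are the eigenvalues of one element of $\g$, and $\varphi$ occurs in a module twisted by this element (Section \ref{sec-mod}).
\item The fields of this module may still grow polynomially at $z=\infty$. We make them bounded by gauge transformations. Their limits then form the required point of $\cX$ (Section \ref{sec-surj}).
\end{itemize}
The use of polarization and of determinantal identities in the first stage follows Linshaw. The second stage relies on the Galois theory of \cite{DM}, \cite{DLM}; compare \cite{Mc} for finite groups. The third adapts the depth argument of Moy and Prasad \cite{MP} and the contraction of Popov \cite{P}.

\subsection*{The equidimensionality conjecture}
We call the action \emph{inner} if there is a $G$--equivariant linear map $J:\g\to V_1$ such that $\xi$ acts as $J(\xi)_{(0)}$.

\begin{theorem}\label{main2}
Assume that $V$ is freely generated or that the action is inner. Then there is a finite, surjective, birational morphism
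\[
(\g\times X_V)\git G\longrightarrow X_{V^G}.
\]
In particular, if $X_V$ is irreducible, then so is $X_{V^G}$.
\end{theorem}

Thus the conjecture of Arakawa and Moreau holds for every reductive orbifold of
\begin{itemize}
\item a Heisenberg or $\beta\gamma$ vertex algebra,
\item a universal affine vertex algebra or $\mathcal W$--algebra which is simple,
\item an admissible affine vertex algebra.
\end{itemize}
Examples and an application to Heisenberg cosets are given in Section \ref{sec-app}.

\subsection*{Remaining questions}
We do not prove the conjecture for arbitrary $V$. We also leave open whether $\Phi$ is injective everywhere, and whether $\cX$ is irreducible whenever $X_V$ is.

\section{Preliminaries}

We write $A=V^G$, and $\pi:V\to A$ for the $G$--equivariant projection. The irreducible $G$--modules are denoted by $W_\lambda$, and the isotypic components of $V$ by $V^\lambda$. We fix a finite-dimensional, graded, $G$--stable space $S\subset V_{>0}$ of strong generators. The translation operator is $T$, and modules are weak modules.

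A point of an associated variety is viewed as a linear functional. Thus $(\xi,x)\in\cX$ means that $x\in V^*$, $x(\vac)=1$ and
\begin{equation}\label{point}
x\big(Y(e^{z\xi}a,z)b\big)\in x(a)x(b)+z^{-1}\C[z^{-1}]\qquad(a,b\in V).
\end{equation}

\subsection{Consequences of simplicity}
Recall that the submodule generated by a vector $m$ is spanned by the vectors $a_{(n)}m$. The next lemma is essentially contained in \cite{DM}, \cite{DLM}.

\begin{lemma}\label{simple}
\begin{enumerate}
\item If $a_1,\dots,a_r\in V$ are linearly independent and $\sum Y(a_i,z)m_i=0$ in some $V$--module, then all $m_i$ vanish.
\item For each irreducible $G$--submodule $U\subset V_\Delta$, there is a $G$--submodule $U'\subset V_{\Delta'}$ such that some $n$-th product is a perfect pairing $U'\times U\to\C\vac$. Every $W_\lambda$ occurs in $V$.
\item $A$ is simple.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By weak associativity, the tuples $(b_i)$ with $\sum Y(b_i,z)m_i=0$ form a submodule of $V\otimes\C^r$. It equals $V\otimes L$ for a subspace $L$. The independence of the $a_i$ forces $L=\C^r$, and the claim follows.

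(2) Let $0\ne u\in U$. Since $u$ generates $V$ and $V_0=\C\vac$, we have $b_{(n)}u=\vac$ for some homogeneous $b$. This gives $U'$. So the set of irreducible modules occurring in $V$ is closed under duals. By (1) it is closed under taking constituents of tensor products. As the action is faithful, it contains every $W_\lambda$.

(3) For $0\ne c\in A$, apply $\pi$ to an identity $\sum b^i_{(n_i)}c=\vac$.
\end{proof}

\subsection{Polarization}
Let $V_{[m]}$ be the span of the monomials
\[
a^1_{(-n_1)}\cdots a^l_{(-n_l)}\vac,\qquad a^i\in S,\quad n_i\ge1,\quad l\le m.
\]
When $G$ is connected, we fix a maximal torus $H$ and a positive system, and identify $\lambda$ with a dominant weight. Let $\zeta_i$ be a basis of the central cocharacters, and put
\[
k(\lambda)=\langle\lambda,2\rho^\vee\rangle+\sum_i|\langle\lambda,\zeta_i\rangle|.
\]
Then $k(\lambda)>0$ for $\lambda\ne0$. If $W_\nu\subset W_\lambda\otimes W_{\lambda'}$, then $k(\nu)\le k(\lambda)+k(\lambda')$, and equality requires $\nu=\lambda+\lambda'$.

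\begin{lemma}\label{polar}
\begin{enumerate}
\item For large $m$, the space $A\cap V_{[m]}$ generates $A$ under the $(-1)$-st product. For each $\lambda$ there is $m$ such that
\[
V^\lambda\subset V_{[m]}+\Span\{c_{(-1)}v\mid c\in A_{>0},\ v\in V\}.
\]
\item Let $G$ be connected. There is a finite set $\Lambda\ni0$ of dominant weights such that every $V^\lambda$ lies in the span of the products
\[
a^1_{(-1)}\cdots a^m_{(-1)}\vac,\qquad a^i\in V^{\lambda_i},\quad\lambda_i\in\Lambda,\quad \textstyle\sum k(\lambda_i)\le k(\lambda).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Li's decreasing filtration \cite{L3} is $G$--stable and finite on each $V_\Delta$. So it is enough to prove the analogous statements in $\gr V$, which is a quotient of $\Sym(S\otimes\C[T])$. By the Cauchy formula, this symmetric algebra is spanned by the images of $\mathcal B=\Sym(S\otimes\C^{\dim S})$ under the homomorphisms induced by linear maps $\C^{\dim S}\to\C[T]$. These preserve polynomial degrees and isotypic types.

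By Hilbert's theorem, $\mathcal B^G$ is finitely generated and each $\mathcal B^\lambda$ is a finite $\mathcal B^G$--module. This gives (1).

For (2), the algebra of highest weight vectors of $\mathcal B$ is finitely generated (cf.\ \cite{Gr}). By Gordan's lemma, so is each subalgebra obtained by prescribing a weak sign for every $\langle\lambda,\zeta_i\rangle$. The function $k$ is additive on the weights of such a subalgebra. We take for $\Lambda$ the weights of all their generators, together with $0$.
\end{proof}

\subsection{Frames}
Let $\cE=\bigoplus_{p\in\C}e^{pz}\C[z^{\pm1}]$. This is a commutative vertex algebra with derivation $d/dz$. A \emph{frame} is an operator $h=e^{z\xi}g(z)$ with $\xi\in\g$ and $g\in G(\C[z^{\pm1}])$. Its \emph{connection} is $\eta=h^{-1}h'\in\g[z^{\pm1}]$. In $V\otimes\cE$ we have, for $a,b\in V$,
\begin{equation}\label{frame}
(ha)_{(n)}(hb)=h\sum_{j\ge0}(P_ja)_{(n+j)}b,
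\end{equation}
where $P_j=h^{-1}h^{(j)}/j!$. Note that $P_0=1$ and $(j+1)P_{j+1}=P_j'+\eta P_j$.

For $h=e^{z\xi}$ we see that $e^{z\xi}V$ is a vertex subalgebra, and it is $V^\xi$. Letting $\xi$ vary, we get a vertex algebra $\widetilde V$ on the space $\C[\g]\otimes V$. It is graded, with $\g^*$ in weight $1$, and it is strongly generated by $\g^*$ and $S$. The group $G$ acts on it, and $\cX=X_{\widetilde V}$ is a closed subvariety of $\g\times S^*$.

\subsection{Modules at infinity}
In such a module all operators act \emph{on the right}, as they do on $V^*$. A \emph{field at infinity} on a space $N$ is a series of operators $a(z)=\sum_{i\in\Z}a[i]z^i$ with $va(z)\in N((z^{-1}))$ for all $v\in N$. We put $a[s]=0$ for $s\notin\Z$, and $\deg$ means the highest power of $z$.

A \emph{module at infinity} for a vertex algebra is a linear map $a\mapsto a(z)$ to such fields, with $\vac(z)=1$, $(Ta)(z)=a'(z)$ and
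\begin{align}
\big[a[i],b(z)\big]&=\sum_{j\ge0}\binom{-i-1}{j}z^{-i-1-j}(a_{(j)}b)(z),\label{comm}\\
(a_{(-1)}b)(z)&=\sum_{i\ge0}z^ia[i]\,b(z)+\sum_{i<0}z^ib(z)\,a[i].\label{nop}
\end{align}
Mutually local fields at infinity generate a vertex algebra, for which $N$ is a module at infinity (cf.\ \cite{L1}, \cite{L4}). Its products are given by
\[
y^M\big(Y(a,y)b\big)(w)=\big((z-w)^Ma(z)b(w)\big)\big|_{z=w+y},\qquad M\gg0.
\]
For vertex algebras over $\C[z^{\pm1}]$ we also require that $a\mapsto a(z)$ be $\C[z^{\pm1}]$--linear.

\section{Differential equations for correlation functions}\label{sec-ode}

Consider the space
\[
E=V/\Span\{c_{(-n)}v\mid c\in A,\ v\in V,\ n\ge2\}.
\]
It is an $R_A$--module under the $(-1)$-st product, and $E^G=R_A$.

For each unordered pair of finite-dimensional, graded, $G$--stable subspaces $U,U'\subset V$, fix an even locality order $M(U,U')\ge0$. For a tensor $t=a_1\otimes\dots\otimes a_m\in U_1\otimes\dots\otimes U_m$, put
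\[
\Psi(t;z)=\prod_{i<j}(z_i-z_j)^{M(U_i,U_j)}\;Y(a_1,z_1)\cdots Y(a_m,z_m)\vac,
\]
and extend linearly in $t$. This is a power series. It does not change if the tensor factors and the variables are permuted simultaneously. We write $\overline\Psi(t;z)$ for its image in $E[[z_1,\dots,z_m]]$.

\begin{lemma}\label{ode}
For each $j$ there is a monic polynomial $P$ with coefficients in $R_A$ such that $P(\partial_{z_j})\overline\Psi(t;z)=0$ for all $t\in U_1\otimes\dots\otimes U_m$.
\end{lemma}
\begin{proof}
Let $n=\dim U_j$, and let $\delta\in U_j^{\otimes n}$ be a non-zero antisymmetric tensor. By Lemma \ref{simple}(1), $\Psi(\delta)\ne0$, and $G$ acts on its coefficients by the character $\det U_j$. By Lemma \ref{simple}(2) there is a homogeneous vector $b$ of the inverse character such that
\[
\Psi(b\otimes\delta;w)\in A[[w_0,\dots,w_n]]
\]
has a coefficient equal to $\vac$, say at the monomial $w^\kappa$. Let $f(w)$ be the image of this series in $R_A[[w]]$, and put
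\[
F(w,z)=\overline\Psi(b\otimes\delta\otimes t;w,z),\qquad\partial=\partial_{w_0}+\dots+\partial_{w_n}.
\]

By associativity, $e^{y\partial}F$ is the image in $E$ of
\[
\prod_{i,l}(y+w_i-z_l)^{M_{il}}\;Y\big(\Psi(b\otimes\delta;w),y\big)\Psi(t;z),
\]
where the $M_{il}$ are the chosen locality orders. For $c\in A$, the image of $Y(c,y)v$ in $E$ contains no positive powers of $y$. With $d=\sum M_{il}$ we therefore get
\begin{equation}\label{cluster}
\partial^{d+1}F=0,\qquad\partial^{d}F=d!\,f(w)\overline\Psi(t;z).
\end{equation}

Let $s_i$ exchange $w_i$ and $z_j$. Antisymmetrization in $n+1$ copies of $U_j$ is zero, so we have Cramer's rule $F=\sum_{i=1}^ns_iF$. By (\ref{cluster}), the term $s_iF$ is killed by $(\partial-\partial_{w_i}+\partial_{z_j})^{d+1}$. Hence the product of these $n$ operators kills $F$. Applying $\partial^d$ and using (\ref{cluster}) again, we obtain
\[
\prod_{i=1}^n(\partial_{z_j}-\partial_{w_i})^{d+1}\;f(w)\overline\Psi(t;z)=0.
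\]
The coefficient of $w^\kappa$ is the required equation.
\end{proof}

\begin{proposition}\label{fg}
The algebra $R_A$ is finitely generated. For each $\lambda$, the span of the vectors $c_{(-1)}v$, with $c\in A_{>0}$ and $v\in V^\lambda$, has finite codimension in $V^\lambda$.
\end{proposition}
\begin{proof}
The space $V_{[m]}$ lies in the span of the coefficients of the series $\Psi(t;z)$, $t\in S^{\otimes l}$, $l\le m$. By Lemma \ref{ode}, its image in $E$ lies in a finite module over a finitely generated subalgebra of $R_A$. We project to the isotypic components and apply Lemma \ref{polar}(1).
\end{proof}

From now on we fix $\varphi\in X_A$ and put $\psi=\varphi\circ\pi\in V^*$. Then
\begin{equation}\label{vacuum}
\psi(c_{(-n)}v)=\delta_{n,1}\,\varphi(c)\psi(v)\qquad(c\in A,\ v\in V,\ n\ge1).
\end{equation}

\begin{proposition}\label{exp}
For $a_i\in U_i$ and $v\in V$ we have
\[
\prod_{i<j}(z_i-z_j)^{M(U_i,U_j)}\;\psi\big(Y(a_1,z_1)\cdots Y(a_m,z_m)v\big)=\sum_{p\in\C^m}e^{p\cdot z}Q_p(z),
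\]
where the $Q_p$ are Laurent polynomials. The exponents $p$ lie in a finite set, and the degrees of $Q_p$ in all variables are bounded above, independently of $v$. For $m=1$ these bounds are also independent of $a_1\in V^\lambda$.
\end{proposition}
\begin{proof}
Apply $\psi$ to the equations of Lemma \ref{ode} for $a_1\otimes\dots\otimes a_m\otimes v$. We get an equation with constant coefficients in each variable, so $\psi(\Psi)$ is an exponential polynomial. Setting the last variable equal to $0$ gives the formula.

Let $m=1$, and write $\langle a,v\rangle=\psi(Y(a,z)v)$. For $a\in V^\lambda$, only the component of $v$ of the dual type contributes. For $c\in A_{>0}$, formula (\ref{vacuum}) gives
\begin{align*}
\langle c_{(-1)}a,v\rangle&=\varphi(c)\langle a,v\rangle+\sum_{j\ge0}z^{-j-1}\langle a,c_{(j)}v\rangle,\\
\langle a,c_{(-1)}v\rangle&=\varphi(c)\langle a,v\rangle+\sum_{j\ge0}(-z)^{-j-1}\langle c_{(j)}a,v\rangle.
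\end{align*}
All pairs on the right have smaller total weight. As in \cite{H}, it follows from Proposition \ref{fg} that the functions $\langle a,v\rangle$, $a\in V^\lambda$, span a finitely generated $\C[z^{-1}]$--submodule of $\cE$. This gives the bounds for $m=1$.

For general $m$, use locality to move $Y(a_i,z_i)$ to the left, and expand in the other variables. The case $m=1$ then bounds the exponents and the degree in $z_i$.
\end{proof}

\section{A twisted module containing $\varphi$}\label{sec-mod}

For $a\in V$ we write $ga=\sum f_i(g)a_i$ with $f_i\in\C[G]$ and $a_i\in V$.

\begin{lemma}\label{galois}
Let $B$ be a $V$--module and $\theta:V\to B$ a homomorphism of $A$--modules. Then there is a homomorphism of $V$--modules $\widetilde\theta:\C[G]\otimes V\to B$ such that $\theta(a)=\widetilde\theta(\sum f_i\otimes a_i)$. Its image is generated by $\theta(V)$.
\end{lemma}
\begin{proof}
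Consider $V$--modules with a compatible rational action of $G$. Every non-zero such module has non-zero invariants. Indeed, take a basis $m_i$ of an irreducible $G$--submodule, and the dual basis $b_i$ of a copy of its dual in $V$. Then $\sum Y(b_i,z)m_i$ is invariant, and it is non-zero by Lemma \ref{simple}.

Let $K=\C[G]\otimes V$ and $K'=\C[G]\otimes B$, viewed as spaces of functions on $G$, with the actions
\begin{align*}
(a_{(n)}F)(g)&=a_{(n)}F(g),&(g'F)(g)&=g'F(g'^{-1}g)&&\text{on }K,\\
(a_{(n)}F)(g)&=(ga)_{(n)}F(g),&(g'F)(g)&=F(gg')&&\text{on }K'.
\end{align*}
Then $K^G\cong V$ consists of the functions $g\mapsto ga$, and $K'^G\cong B$ consists of the constants. Let $\Gamma\subset K^G\oplus K'^G$ be the graph of $\theta$, and let $L$ be the $V$--submodule it generates. For $\gamma\in\Gamma$, the invariant part of $a_{(n)}\gamma$ is $\pi(a)_{(n)}\gamma$. Hence $L^G=\Gamma$.

So the kernel and the cokernel of $L\to K$ have no invariants, and $L\cong K$. We take for $\widetilde\theta$ the composite $K\cong L\to K'\to B$, where the last map is evaluation at $1\in G$.
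\end{proof}

\begin{proposition}\label{module}
There are $\xi_0\in\g$, a module at infinity $N$ for the vertex algebra $\cV=e^{z\xi_0}V[z^{\pm1}]$, and a vector $0\ne v\in N$ such that:
\begin{enumerate}
\item $vc(z)\in\varphi(c)v+z^{-1}N[[z^{-1}]]$ for all $c\in A$;
\item for each $\lambda$, the degrees of $v(e^{z\xi_0}a)(z)$, $a\in V^\lambda$, are bounded above.
\end{enumerate}
\end{proposition}
\begin{proof}
In Proposition \ref{exp}, divide $Q_p$ by $\prod(z_i-z_j)^{M(U_i,U_j)}$ and expand in the domain $|z_1|\gg\dots\gg|z_m|$. Each coefficient is a linear functional of the last argument. Let $N'\subset V^*$ be the span of $\psi$ and of all these functionals. By Proposition \ref{exp}, the formula
\[
\psi'\circ Y(a,z)=\sum_pe^{pz}\,\psi'a^p(z)\qquad(\psi'\in N')
\]
defines mutually local fields at infinity $a^p(z)$ on $N'$, and $\psi$ is a cyclic vector. By locality, such a field vanishes if it kills $\psi$. So for each $a$ only finitely many $a^p$ are non-zero, and $c^p=0$ for $c\in A$, $p\ne0$.

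Let $N$ be a simple quotient of $N'$ with respect to the coefficients of these fields, and let $v$ be the image of $\psi$. The fields $a^p(z)$ on $N$ generate a vertex algebra $B_0$. Put $B=B_0\otimes\Span\{e^{pz}\mid p\in\C\}$. Weak associativity in $V$ says that
\[
\iota:V\to B,\qquad\iota(a)=\sum_pa^p\otimes e^{pz},
\]
is a homomorphism of vertex algebras. It is injective because $V$ is simple.

Let $\mathcal D$ be the derivation of $B$ which multiplies $B_0\otimes e^{pz}$ by $p$. It kills $\iota(A)$, so Lemma \ref{galois} applies to $\theta=\mathcal D\iota$. For $f\in\C[G]$ put $\gamma(f)=\widetilde\theta(f\otimes\vac)$. We claim that $\gamma(f)$ is a scalar.

Let $\omega\in A$ be the conformal vector. The operator $T_B-\iota(\omega)_{(0)}$ commutes with the action of $V$ and vanishes on $\theta(V)$. Hence it kills $\gamma(f)$, and so $T_B\gamma(f)=0$. A field at infinity satisfying $b'+pb=0$ is zero for $p\ne0$ and constant for $p=0$. Thus $\gamma(f)$ is a constant operator on $N$. It is killed by all $\iota(a)_{(n)}$ with $n\ge0$, so it commutes with all $a^p(z)$. Since $N$ is simple of countable dimension, Schur's lemma proves the claim.

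Now $\gamma\in\C[G]^*$ acts on every rational $G$--module, and $\mathcal D\iota(a)=\iota(\gamma a)$. Therefore $\gamma$ is a semisimple derivation of $V$. For $G$--submodules $U,U'\subset V$, the $G$--map $Y(\cdot,z)\cdot:U\otimes U'\to V((z))$ is injective. So $\gamma$ acts on $U\otimes U'$ as $\gamma\otimes1+1\otimes\gamma$. Since every $W_\lambda$ occurs in $V$, this means that $\gamma\in\g$.

If $\gamma a=pa$, then $\iota(a)=a^p\otimes e^{pz}$. So with $\xi_0=-\gamma$, the map $z^je^{z\xi_0}a\mapsto z^ja^p(z)$ makes $N$ a module at infinity for $\cV$. Properties (1) and (2) follow from (\ref{vacuum}) and Proposition \ref{exp}.
\end{proof}

\section{Surjectivity of $\Phi$}\label{sec-surj}

\subsection{Leading coefficients}

\begin{lemma}\label{lead}
Let $v$ be a vector in a module at infinity, and let $s,t\in\Q$. Assume that
\[
\deg va(z)\le s,\qquad\deg vb(z)\le t,\qquad\deg v(a_{(j)}b)(z)\le s+t\quad(j\ge0).
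\]
Then $\deg va[s]b(z)\le t$, $\ \deg v(a_{(-1)}b)(z)\le s+t$, and
\[
v(a_{(-1)}b)[s+t]=va[s]b[t]=vb[t]a[s].
\]
\end{lemma}
\begin{proof}
By (\ref{comm}), $z^iv[a[i],b(z)]$ has degree at most $s+t-1$ for every $i$. So in (\ref{nop}) we may move finitely many $a[i]$ across $b(z)$. Modulo terms of degree less than $s+t$, we get
\[
v(a_{(-1)}b)(z)\equiv\sum_{i\ge s}z^iva[i]b(z)+\sum_{i<s}z^ivb(z)a[i]\equiv z^sva[s]b(z)\equiv z^svb(z)a[s].
\]
All claims follow.
\end{proof}

Let $(\cV_s)_{s\in\Q}$ be an increasing filtration of $\cV$ such that $A\subset\cV_0$ and $(\cV_s)_{(n)}\cV_t\subset\cV_{s+t}$ for all $n$. We call a vector $v$ \emph{adapted} if
\[
\deg va(z)\le s\quad(a\in\cV_s),\qquad vc[0]=\varphi(c)v\quad(c\in A).
\]
By Lemma \ref{lead}, the \emph{leading operators} $a[s]$, $a\in\cV_s$, preserve the space of adapted vectors and commute on it.

\begin{lemma}\label{eigen}
If some module at infinity has a non-zero adapted vector, then some module at infinity has a non-zero adapted vector which is an eigenvector of all leading operators. The eigenvalues $\chi_s(a)$ of $a[s]$ satisfy
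\begin{equation}\label{char}
\chi_{s+t}(a_{(-n)}b)=\delta_{n,1}\,\chi_s(a)\chi_t(b)\qquad(a\in\cV_s,\ b\in\cV_t,\ n\ge1).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Omega\ne0$ be the space of adapted vectors in $N$. Let $\cU$ be the algebra generated by the coefficients of the fields, and let $I$ be the right ideal annihilating $\Omega$. Then $\cU/I$ is the submodule of a product of copies of $N$ generated by the tuple $(v)_{v\in\Omega}$. Every field has finite degree on this tuple, and hence on all of $\cU/I$ by (\ref{comm}). So $\cU/I$ and its quotients are modules at infinity, generated by an adapted vector.

Let $I'$ be a proper right ideal with $\sigma I'\subset I'$. We claim that $I'+(\sigma-c)\cU$ is proper for some $c\in\C$. Otherwise there are $u_c$ with $(\sigma-c)u_c\equiv1$ modulo $I'$. Since $\cU$ has countable dimension, there is a non-trivial finite relation $\sum\alpha_cu_c=0$. Multiplying it on the left by $\prod(\sigma-c)$ gives a non-zero polynomial $q$ with $q(\sigma)\in I'$. Take $q$ of minimal degree, and write $q(\sigma)=q_1(\sigma)(\sigma-c)$. Then $q_1(\sigma)\equiv q(\sigma)u_c\equiv0$, a contradiction.

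The leading operators satisfy $\sigma I\subset I$ and commute modulo $I$. We apply the claim successively to a countable spanning set of them. The union of the resulting ideals is proper, and the quotient by it is the required module. Formula (\ref{char}) follows from Lemma \ref{lead} and from $\chi_s(Ta)=0$.
\end{proof}

\subsection{Finite groups}

\begin{proposition}\label{finite}
If $G$ is finite, then $\varphi$ extends to a point of $X_V$.
\end{proposition}
\begin{proof}
Here $\cV=V[z^{\pm1}]$. For $r\in\Z_{\ge0}$, filter $\cV$ by placing $z^jA$ in degree $j$ and $z^j\ker\pi$ in degree $j+r$. By Proposition \ref{module}, non-zero adapted vectors exist for large $r$. Take the least such $r$.

If $r>0$, then $va[r]b[r]=v(a_{(-1)}b)[2r]=0$ for adapted $v$ and $a,b\in V$. So some non-zero adapted vector is killed by all $a[r]$, which contradicts the choice of $r$. Hence $r=0$, and Lemma \ref{eigen} gives the extension.
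\end{proof}

\subsection{Connected groups}
Let $G$ be connected. A \emph{datum} $(h,\mu,r)$ consists of a frame $h\in e^{z\xi_0}G(\C[z^{\pm1}])$, a rational cocharacter $\mu$ of $H$, and a number $r\in\Q_{\ge0}$. We require that every non-zero component $z^j\eta_{j,\alpha}$ of the connection, where $\alpha$ is a root or $0$, satisfy
\begin{equation}\label{conn}
j+\langle\alpha,\mu\rangle\le0.
\end{equation}
Let $\xi\in\g$ be the sum of those $\eta_{j,\alpha}$ for which equality holds.

Write $V^\lambda_\beta$ for the subspace of $V^\lambda$ of $H$--weight $\beta$. We filter $\cV=hV[z^{\pm1}]$ by placing
\[
z^jhV^\lambda_\beta\quad\text{in degree}\quad j+\langle\beta,\mu\rangle+rk(\lambda).
\]
By (\ref{conn}), the operators $P_j$ in (\ref{frame}) do not raise the degree, and the part of $P_j$ which preserves it is $z^{-\mu}\xi^jz^\mu/j!$. So the filtration is compatible with all products. We call the datum \emph{realised} if some module at infinity has a non-zero adapted vector.

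\begin{lemma}\label{gen}
If $v$ satisfies the degree bounds of a datum for all elements of $hV^\lambda$ with $\lambda\in\Lambda$, then it satisfies them for all elements of $\cV$.
\end{lemma}
\begin{proof}
We use induction on conformal weight. By Lemma \ref{polar}(2), it is enough to show that $h(a_{(-1)}b)$ satisfies the bound $s+t$, when $ha\in\cV_s$, $hb\in\cV_t$ and $a,b$ have positive weights. By (\ref{frame}), the products $(ha)_{(j)}(hb)$ with $j\ge0$ lie in $\cV_{s+t}$ and involve only smaller conformal weights. The same holds for $(ha)_{(-1)}(hb)-h(a_{(-1)}b)$. So Lemma \ref{lead} applies.
\end{proof}

\begin{lemma}\label{min}
There is a realised datum with the least possible $r$.
\end{lemma}
\begin{proof}
By Proposition \ref{module} and Lemma \ref{gen}, $(e^{z\xi_0},0,r)$ is realised for large $r$.

Let $(h,\mu,r)$ be realised. Degrees of fields are integers. So by Lemma \ref{gen}, $(h,\mu',r')$ is a realised datum whenever $r'\ge0$ and
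\[
\langle\beta,\mu'\rangle+r'k(\lambda)\ge\lfloor\langle\beta,\mu\rangle+rk(\lambda)\rfloor,\qquad-\langle\alpha,\mu'\rangle\ge\lfloor-\langle\alpha,\mu\rangle\rfloor.
\]
Here $\lambda\in\Lambda$, $\beta$ runs over the weights of $W_\lambda$, and $\alpha$ runs over the roots. This is a finite system with a fixed integer matrix and an integer right hand side. The minimum of $r'$ is attained at a rational point. It lies in $\frac1e\Z$, where $e$ depends only on the matrix. Hence every realised value of $r$ is at least as large as a realised value in $\frac1e\Z_{\ge0}$.
\end{proof}

Given a realised datum, choose an eigenvector as in Lemma \ref{eigen}. Define $x\in V^*$ by
\[
x(a)=\chi_{\langle\beta,\mu\rangle+rk(\lambda)}(ha)\qquad(a\in V^\lambda_\beta).
\]
Then $x|_A=\varphi$. By (\ref{frame}) and (\ref{char}), for $a\in V^\lambda$ and $b\in V^{\lambda'}$ we have
\begin{equation}\label{top}
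x\big(\mathrm{pr}\,Y(e^{y\xi}a,y)b\big)\in x(a)x(b)+y^{-1}\C[y^{-1}].
\end{equation}
If $r=0$, then $\mathrm{pr}$ is the identity. If $r>0$, then $\mathrm{pr}$ is the projection to $V^{\lambda+\lambda'}$ when $k(\lambda+\lambda')=k(\lambda)+k(\lambda')$, and it is zero otherwise.

Put
\[
D_\lambda=\{x\circ f\mid f\in\Hom_G(W_\lambda,V)\}\subset W_\lambda^*,\qquad\Sigma=\{\lambda\mid D_\lambda\ne0\}.
\]
We write $uu'$ for the Cartan product on $\bigoplus_\lambda W_\lambda$, normalised to be commutative and associative.

\begin{lemma}\label{flag}
Let $r>0$. Then $\Sigma$ is a monoid on which $k$ is additive. For $\lambda\in\Sigma$, the space $D_\lambda$ is a $\xi$--stable line $\C\ell_\lambda$, and its stabiliser in $G$ is parabolic. For $\lambda,\lambda'\in\Sigma$, the bilinear form $\ell_{\lambda+\lambda'}(uu')$ is a non-zero multiple of $\ell_\lambda(u)\ell_{\lambda'}(u')$.
\end{lemma}
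\begin{proof}
The first claim is immediate from (\ref{top}). Taking $b=\vac$ gives $x\circ(T+\xi)=0$, so each $D_\lambda$ is $\xi$--stable.

Let $f:W_\lambda\to V$ and $f':W_{\lambda'}\to V$ be $G$--maps. The map $u\otimes u'\mapsto\mathrm{pr}\,Y(fu,y)f'u'$ factors through the Cartan product. So there is $F(y)\in D_{\lambda+\lambda'}((y))$ such that
\begin{equation}\label{two}
F(y)\big((e^{y\xi}u)u'\big)\in x(fu)\,x(f'u')+y^{-1}\C[y^{-1}].
\end{equation}
Let $xf$ and $xf'$ run over bases of $D_\lambda$ and $D_{\lambda'}$. The resulting forms (\ref{two}) have independent constant terms. So they are independent over $\C(y)$, and hence over $\C((y))$. It follows that $\dim D_\lambda\dim D_{\lambda'}\le\dim D_{\lambda+\lambda'}$. Then $(\dim D_\lambda)^m\le\dim W_{m\lambda}$, which is a polynomial in $m$. Therefore $\dim D_\lambda\le1$.

We omit the index of $\ell$. Let $\mathsf n$ be the nilpotent part of $\xi$; then $\ell\circ\mathsf n=0$. For $\lambda,\lambda'\in\Sigma$, formula (\ref{two}) shows that the form $\ell((e^{y\xi}u)u')$ is proportional, over $\C((y))$, to a form with rational coefficients. Since $e^{py}$ is not rational for $p\ne0$, only one generalised eigenspace of $\xi$ in $W_\lambda$ contributes to it. We conclude that
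\begin{equation}\label{jj}
\ell\big((e^{y\mathsf n}u)u'\big)=c\,y^{j(\lambda,\lambda')}\ell(u)\ell(u')+\text{lower powers of }y,
\end{equation}
for some $c\ne0$ and $j(\lambda,\lambda')\in\Z_{\ge0}$.

We show that $j=0$. We have $j(\lambda,\lambda')\le\dim W_\lambda$, and $j$ is symmetric because $\ell\circ\mathsf n=0$. Taking the leading coefficient in $y'$ of $\ell((e^{y\mathsf n}u)u'(e^{y'\mathsf n}u''))$ gives $j(\lambda,\lambda')\le j(\lambda,\lambda'+\lambda'')$. Fix $\lambda$, and choose $\lambda_0\in\Sigma$ so that $j_0=j(\lambda,\lambda_0)$ is maximal. Then $j(\lambda,\lambda_0+i\lambda)=j_0$ for all $i\ge0$.

Take $u\in W_\lambda$ and $u_0\in W_{\lambda_0}$ outside the kernels of $\ell$. By (\ref{jj}) and induction on $m$, the polynomial
\[
\ell\big((e^{y_1\mathsf n}u)\cdots(e^{y_m\mathsf n}u)\,u_0\big)
\]
has degree $j_0$ in each variable and contains the monomial $(y_1\cdots y_m)^{j_0}$. Setting all $y_i$ equal, we get $mj_0\le j(m\lambda,\lambda_0)\le\dim W_{\lambda_0}$ for all $m$. Hence $j_0=0$.

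Now (\ref{jj}) is the last claim of the lemma. In particular, $\ell_\lambda\otimes\ell_\lambda$ lies in the Cartan component of $W_\lambda^*\otimes W_\lambda^*$. By Kostant's theorem (cf.\ \cite{Lic}), this holds only if $\ell_\lambda$ is a highest weight vector for some Borel subgroup.
\end{proof}

\begin{lemma}\label{lower}
If a datum with $r>0$ is realised, then so is a datum with smaller $r$.
\end{lemma}
\begin{proof}
Let $\lambda_1$ be the sum of the elements of $\Sigma\cap\Lambda$, and let $P$ be the stabiliser of $D_{\lambda_1}$. By Lemma \ref{flag}, $P$ is parabolic, it stabilises every $D_\lambda$ with $\lambda\in\Sigma\cap\Lambda$, and $\xi\in\Lie P$.

Put $s=\exp(2\pi i\mu)$. The functional $x$ vanishes on $V^\lambda_\beta$ unless $\langle\beta,\mu\rangle+rk(\lambda)\in\Z$, so $s\in P$. Also $s$ centralises $\xi$, by the definition of $\xi$. Choose a Borel subgroup of $Z_P(s)^0$ whose Lie algebra contains $\xi$, and extend it to a Borel subgroup $B^-$ of $P$. Then $B^-$ contains a maximal torus of $Z_G(s)^0$. This torus is $gHg^{-1}$ for some $g\in Z_G(s)^0$.

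The group $Z_G(s)^0$ is generated by $H$ and the root subgroups with $\langle\alpha,\mu\rangle\in\Z$. So $g(z)=z^{-\mu}gz^\mu$ belongs to $G(\C[z^{\pm1}])$ and preserves degrees, while $g(z)^{-1}g'(z)$ lowers them by one. Replacing $h$ by $hg(z)$ therefore keeps (\ref{conn}) and the filtration. It replaces $(\xi,x)$ by $(\mathrm{Ad}(g^{-1})\xi,x\circ g)$. Hence we may assume that $H\subset B^-\subset P$ and $\xi\in\Lie B^-$.

Take the positive system opposite to $B^-$, and let $2\rho_1^\vee$ be the sum of its coroots. For $\lambda\in\Sigma\cap\Lambda$, the functional $x$ vanishes on $V^\lambda_\beta$ unless $\beta$ is the highest weight $\beta_\lambda$ of $W_\lambda$ for this system. Since $k$ is additive on $\Sigma$, no $\langle\lambda,\zeta_i\rangle$ changes sign on $\Sigma$. So for suitable signs, $\nu=2\rho_1^\vee+\sum\pm\zeta_i$ satisfies
\[
\langle\beta_\lambda,\nu\rangle=k(\lambda)\qquad(\lambda\in\Sigma\cap\Lambda).
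\]

Consider $(h,\mu+\epsilon\nu,r-\epsilon)$ for a small rational $\epsilon>0$. Condition (\ref{conn}) still holds, since $\langle\alpha,\nu\rangle\le0$ for all $\alpha$ occurring in $\xi$. The degree bound on $hV^\lambda_{\beta_\lambda}$, $\lambda\in\Sigma\cap\Lambda$, is unchanged. On each of the other, finitely many, spaces $hV^\lambda_\beta$ with $\lambda\in\Lambda$, the leading operators kill our eigenvector. The degrees there are integers strictly below the old bound, so they also satisfy the new one. By Lemma \ref{gen}, the new datum is realised.
\end{proof}

\begin{theorem}\label{surj}
The morphism $\Phi$ is surjective.
\end{theorem}
\begin{proof}
Let $G$ be connected. By Lemmas \ref{min} and \ref{lower}, a datum with $r=0$ is realised. For this datum (\ref{top}) is (\ref{point}). So $(\xi,x)\in\cX$ and $x|_A=\varphi$.

In general, $V^{G^0}$ is simple and strongly finitely generated, by Lemma \ref{simple} and Proposition \ref{fg}. We first extend $\varphi$ to $V^{G^0}$ by Proposition \ref{finite}, and then apply the connected case.
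\end{proof}

\section{The fibres of $\Phi$}

We view elements of $\widetilde V^G=(\C[\g]\otimes V)^G$ as equivariant polynomial maps $I:\g\to V$. The invariant functions on $\cX$ are then the functions $x(I(\xi))$. Let $\xi_s$ be the semisimple part of $\xi$.

\begin{lemma}\label{recover}
For $(\xi,x)\in\cX$ and $I\in\widetilde V^G$, the number $x(I(\xi_s))$ depends only on $x|_A$.
\end{lemma}
\begin{proof}
By (\ref{point}) and locality, the functions $x(Y^\xi(a_1,z_1)\cdots Y^\xi(a_m,z_m)\vac)$ are rational. Since $Y(a,z)=Y^\xi(e^{-z\xi}a,z)$, we have
\[
x\big(Y(a_1,z_1)\cdots Y(a_m,z_m)\vac\big)=\sum_pe^{-p\cdot z}F_p(z)
\]
with unique rational functions $F_p$. Replacing $a_i$ by $\xi_sa_i$ multiplies $F_p$ by $p_i$. On invariant tensors, the left hand side is determined by $x|_A$. So it remains determined after $\xi_s$ is applied to any of the factors of such a tensor.

By Lemma \ref{simple}(2), choose pairs $U_l,U_l'\subset V$ such that $\bigoplus U_l$ is faithful. Matrix coefficients give a surjective $G$--map $\bigoplus U_l'\otimes U_l\to\g^*$. So a map $I$ of degree $n$ lifts to an invariant tensor in $(\bigoplus U_l'\otimes U_l)^{\otimes n}\otimes V$. Apply $\xi_s$ to each factor $U_l$. The pairings $U_l'\times U_l\to\C\vac$ are coefficients of operator product expansions. Hence $x(I(\xi_s))$ is obtained from the corresponding correlation functions by taking residues.
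\end{proof}

\begin{lemma}\label{null}
If $(\xi,x)\in\cX$ and $x$ vanishes on $A_{>0}$, then $(\xi,x)$ lies in the null cone of $\g\times S^*$.
\end{lemma}
\begin{proof}
By Lemma \ref{recover}, $\xi$ belongs to the nilpotent cone $\mathcal N$. Let $\C^\times$ act on $\mathcal N\times S^*$ through the second factor only, according to conformal weight. (We pass to a double cover if weights are half-integral.) Call a point semistable if some $G$--invariant function of positive weight does not vanish on it. The semistable locus has the projective good quotient $\mathrm{Proj}\,\C[\mathcal N\times S^*]^G$ by $G\times\C^\times$.

If the lemma fails, then $(\xi,x)$ is semistable. Rescale it by $\tau^{-1}$, using the grading of $\widetilde V$, and let $\tau\to0$. We apply semistable reduction (cf.\ \cite[Lemma 5.3]{Mu}): after a finite extension $K$ of $\C((\tau))$ and a translation by $(G\times\C^\times)(K)$, this curve has a semistable limit. We obtain a $K$--point $(\xi',x')$ of $\cX$ with $x'(A_{>0})=0$, and $c\in K^\times$, such that
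\[
\xi'\to\bar\xi,\qquad c^\Delta x'(a)\to\bar x(a)\quad(a\in S\cap V_\Delta),
\]
and $(\bar\xi,\bar x)$ is semistable. Some invariant of positive weight is unbounded on $(\xi',x')$, so $c\to0$.

Let $F_pV$ be the span of the monomials $a^1_{(-n_1)}\cdots a^l_{(-n_l)}\vac$ in which the weights of the $a^i\in S$ add up to at most $p$. We have $(F_pV)_{(j)}F_qV\subset F_{p+q-1}V$ for $j\ge0$, and $\gr^FV$ is a quotient of $\Sym(S\otimes\C[T])$ (cf.\ \cite{L2}). By (\ref{point}),
\[
x'\big((T^na)_{(-1)}b\big)=x'\big((-\xi')^na\big)x'(b)-\sum_{j\ge1}\frac1{j!}\,x'\big((\xi'^jT^na)_{(j-1)}b\big).
\]
By induction on $p$, the functional $c^px'$ has a limit on $F_pV$. The limits induce on $\Sym(S\otimes\C[T])$ the character $T^na\mapsto\bar x((-\bar\xi)^na)$.

Every bihomogeneous invariant of positive degree in this algebra lifts to an element of $A_{>0}$, so the character kills it. Thus the tuple $(\bar x\circ\bar\xi^n)_{n\ge0}$ is unstable. Let $D\subset S^*$ be its span. By the Hilbert--Mumford criterion, $D$ lies in the sum $S^*_+$ of the positive weight spaces of some cocharacter $\nu$. Let $P_\nu\subset G^0$ be the corresponding parabolic subgroup. The set
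\[
\{gP_\nu\mid D\subset gS^*_+\}\subset G^0/P_\nu
\]
is closed, non-empty and stable under $\exp(\C\bar\xi)$. By Borel's fixed point theorem, we may conjugate $\nu$ so that also $\bar\xi\in\Lie P_\nu$. Then $\nu$ contracts $(\bar\xi,\bar x)$ to a point of $\mathcal N\times\{0\}$. This contradicts semistability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Surjectivity is Theorem \ref{surj}. The map $\Phi$ is a graded morphism of affine cones, and $\Phi^{-1}(0)=\{0\}$ by Lemma \ref{null}. So $\Phi$ is finite.

Let $(\xi,x)$ and $(\xi',x')$ have the same image, with $\xi$ regular semisimple. Lemma \ref{recover} for $I\in\C[\g]^G$ shows that $\xi'$ is regular semisimple too. By the same lemma, all invariant functions on $\cX$ then agree at the two points.
\end{proof}

\section{Freely generated algebras and inner actions}\label{sec-app}

\begin{proof}[Proof of Theorem \ref{main2}]
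Regular semisimple elements are dense in $\g$. So by Theorem \ref{main} it is enough to find a $G$--equivariant isomorphism $\cX\cong\g\times X_V$ over $\g$.

Let $V$ be freely generated, and choose $S$ minimal. For Li's filtration, $\gr\widetilde V$ is a quotient of $\C[\g]\otimes\Sym(S\otimes\C[T])$. The two spaces have the same character, so they coincide. Hence $R_{\widetilde V}=\C[\g]\otimes\Sym S$ and $\cX=\g\times S^*$.

Let the action be inner, and put $J=J(\xi)$. We have $J_{(0)}J=J([\xi,\xi])=0$, so $J_{(0)}$ and $J_{(1)}$ commute. The commutator formula gives
\[
[J_{(1)},Y(a,z)]=Y\big((J_{(1)}+z\xi)a,z\big).
\]
Therefore $\exp J_{(1)}$ is an isomorphism $V\to V^\xi$. It is polynomial in $\xi$ and $G$--equivariant, and this gives the claim.
\end{proof}

For a freely generated algebra, $X_V$ is an affine space. For an admissible affine vertex algebra it is the closure of a nilpotent orbit \cite{Ar2}, and every action is inner. Since $V^G$ is simple and strongly finitely generated, we obtain the cases of the equidimensionality conjecture listed in the Introduction.

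\begin{corollary}
The following associated varieties are irreducible, with the stated normalisations.
\begin{enumerate}
\item For the simple algebra $\mathcal W_{1+\infty}$ of central charge $-n$, the normalisation is $\C^{2n}$.
\item For the $O_n$--orbifold of the Heisenberg vertex algebra of rank $n$, it is $(\mathfrak{so}_n\times\C^n)\git O_n$.
\item Let $\g$ be simple with adjoint group $G$, and let $V^k(\g)$ be simple. For $V^k(\g)^G$ the normalisation is $(\g\times\g)\git G$, of dimension $\dim\g$.
\end{enumerate}
\end{corollary}
\begin{proof}
In each case $(\g\times X_V)\git G$ is normal, so Theorem \ref{main2} identifies it with the normalisation. The algebra in (1) is the $GL_n$--orbifold of $n$ copies of the $\beta\gamma$ system \cite{KR}. The invariants of $(\xi,u,u^*)\in\mathfrak{gl}_n\times\C^n\times(\C^n)^*$ are freely generated by $\mathrm{tr}\,\xi^i$ and $u^*(\xi^{i-1}u)$, $1\le i\le n$.
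\end{proof}

The algebra in (1) needs $n^2+2n$ strong generators \cite{Lin2}. The dimension $2n$ agrees with that of the family of its irreducible modules constructed in \cite{Ad}.

\begin{corollary}
Let $\mathfrak t\subset V_1$ generate a non-degenerate Heisenberg vertex algebra $M(1)$. Assume that its zero modes integrate to a faithful rational action of a torus $H$ with Lie algebra $\mathfrak t$, fixing the conformal vector. Let $C$ be the commutant of $M(1)$. If $X_V$ is irreducible, then $X_C$ is irreducible and $\dim X_C=\dim X_V\git H$.
\end{corollary}
\begin{proof}
We have $V^H=M(1)\otimes C$, so $X_{V^H}=\mathfrak t^*\times X_C$. By Theorem \ref{main2}, this is the image of $\mathfrak t\times(X_V\git H)$ under a finite morphism.
\end{proof}

In particular, the parafermion algebras of all admissible levels have irreducible associated varieties.

\end{document}
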